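\documentclass[a4paper,11pt,leqno]{amsart}

\usepackage{amssymb}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\Leb}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Menger curvature and rectifiability in metric spaces of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
We prove that a metric space $X$ is $n$-rectifiable if
\[ \int_X\dotsi\int_X \frac{|\Gamma(z_0,\dotsc,z_{n+1})|}{\operatorname{diam}\{z_0,\dotsc,z_{n+1}\}^{(n+1)(n+2)}}\,d\Hn z_{n+1}\dotsm d\Hn z_0<\infty, \]
where $\Gamma$ is the Cayley--Menger determinant. The case $n=1$ contains Hahlomaa's theorem. The result follows from a pointwise Dini condition on almost isometric embeddings into normed spaces, and the Carleson version of that condition implies uniform rectifiability. For $n=1$ the pointwise curvature condition is also necessary. For $n\ge2$ no Lipschitz curvature integrand gives a necessary and sufficient condition.
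\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be a metric space and fix an integer $n\ge1$. We write $d(Z)$ for the diameter of $Z\subset X$, $B(x,r)$ for a closed ball and $\Hn$ for the Hausdorff measure. For $z_0,\dotsc,z_k\in X$ put
\[ \Gamma(z_0,\dotsc,z_k)=\det\Bigl(\tfrac12\bigl(d(z_0,z_i)^2+d(z_0,z_j)^2-d(z_i,z_j)^2\bigr)\Bigr)_{i,j=1}^k,\qquad \Gamma(z_0)=1. \]
This is a constant multiple of the Cayley--Menger determinant, so it is symmetric in the points. In a Euclidean space it is the square of $k!$ times the volume of the simplex. In general it may be negative. Define
\[ \kappa(z_0,\dotsc,z_{n+1})=\frac{|\Gamma(z_0,\dotsc,z_{n+1})|}{d(\{z_0,\dotsc,z_{n+1}\})^{(n+1)(n+2)}},\qquad
\M(X)=\int_X\dotsi\int_X\kappa\,d\Hn z_{n+1}\dotsm d\Hn z_0, \]
with $\kappa=0$ when all the points coincide. If $n=1$, Heron's formula gives
\begin{equation}\label{heron}
\kappa\le \frac{c(z_0,z_1,z_2)^2}{4},\qquad \kappa\le\frac32\,\frac{\partial(z_0,z_1,z_2)}{d(\{z_0,z_1,z_2\})^3},
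\end{equation}
where $c$ is the Menger curvature and $\partial$ is the sum of the two shorter sides minus the longest one. A metric space is \emph{$n$-rectifiable} if countably many Lipschitz images of subsets of $\R^n$ cover $\Hn$-almost all of it.

Our main result is the following.

\begin{theorem}\label{thm1}
Every metric space $X$ with $\M(X)<\infty$ is $n$-rectifiable.
\end{theorem}

For sets of finite length in Euclidean space, David and L\'eger \cite{Leg} showed that integrability of $c^2$ implies rectifiability. Hahlomaa \cite{Hah} proved this in all metric spaces, for both majorants in \eqref{heron}. Thus his theorems follow from the case $n=1$ of Theorem~\ref{thm1}. For $n\ge2$, curvatures of Menger type were studied in Hilbert spaces by Lerman and Whitehouse \cite{LW}, who asked for versions in non-Euclidean metric spaces. Meurer \cite{Meu} extended L\'eger's theorem to $n$-dimensional sets in Euclidean space, and Goering \cite{Goe} gave pointwise versions. These works, like those on $\beta$-numbers \cite{AT,ENV}, use the affine planes of an ambient linear space. In general metric spaces the flatness criteria of Cheeger and Colding \cite{CC}, Bate \cite{Bate}, and Bate, Hyde and Schul \cite{BHS} are two-sided: the space must fill out the model ball. A curvature condition allows holes, and our task is to show that holes are rare.

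We shall in fact allow arbitrary normed spaces as models. Let $\mu$ be a Borel measure on a separable space $X$. For a Borel set $W$ and $r>0$ put
\begin{equation}\label{iota}
\iota(W,r)=\inf_{V,f}\ r^{-2n}\iint_{W^2}\min\bigl\{1,\bigl|r^{-2}d(y,z)^2-\|f(y)-f(z)\|^2\bigr|\bigr\}\,d\mu y\,d\mu z,
\end{equation}
where $V$ runs over the $n$-dimensional normed spaces and $f:W\to V$ over the Borel maps. Clearly
\begin{equation}\label{mono}
\iota(W,r)\le (r'/r)^{2n+2}\iota(W',r')\quad\text{if $W\subset W'$ and $r\le r'$.}
\end{equation}
Write $\iota(x,r)=\iota(B(x,r),r)$. Set $\iota_\delta(x,r)=\iota(x,r)$ if $\mu(B(x,r))\ge\delta r^n$, and $\iota_\delta(x,r)=0$ otherwise. These numbers are a variant of the coefficients $\iota_{1,n}$ of F\"assler and Violo \cite{FV}, and on Ahlfors regular spaces they are at most a constant times those coefficients.

\begin{theorem}\label{thm2}
Let $\mu$ be a finite Borel measure on a separable metric space. Consider the points $x$ at which $\limsup_{r\to0}r^{-n}\mu(B(x,r))>0$ and one of the following holds:
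\begin{itemize}
\item[\rm(a)] $\int_{B(x,1)^{n+1}}\kappa(x,z_1,\dotsc,z_{n+1})\,d\mu^{n+1}<\infty$,
\item[\rm(b)] $\int_0^1\iota_\delta(x,r)\,dr/r<\infty$ for every $\delta>0$.
\end{itemize}
The set of these points is $n$-rectifiable.
\end{theorem}

Recall that $X$ is \emph{Ahlfors $n$-regular} if $\Hn(B(x,r))$ is comparable to $r^n$ for $0<r<d(X)$. It is \emph{uniformly $n$-rectifiable} if, in addition, a fixed proportion of each such ball lies in an $L$-Lipschitz image of a subset of a Euclidean $n$-ball of radius $r$, with $L$ fixed. By \cite{Sch2} the images may then be taken bi-Lipschitz.

\begin{theorem}\label{thm3}
Let $X$ be complete and Ahlfors $n$-regular, and let $\mu=\Hn$. Suppose that for some $C<\infty$ one of the estimates
\[ \M(B(x_0,r_0))\le Cr_0^n,\qquad \int_{B(x_0,r_0)}\int_0^{r_0}\iota(x,r)\,\frac{dr}r\,d\mu x\le Cr_0^n \]
holds for all $x_0\in X$ and $r_0>0$. Then $X$ is uniformly $n$-rectifiable.
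\end{theorem}

F\"assler and Violo \cite{FV} proved that their Carleson condition gives big bi-Lipschitz pieces when $n=1$, and they left the case $n\ge2$ open. Theorem~\ref{thm3} settles it. For related results in Heisenberg groups see \cite{FPZ}.

We say that $\mu$ is \emph{$\tau$-flat at $(x,r)$} if there are a Borel set $Z$ with $x\in Z\subset B(x,r)$, an $n$-dimensional normed space $V$ and a map $h:Z\to V$ with $h(x)=0$ such that
\begin{itemize}
\item $\mu(B(x,r)\setminus Z)\le\tau r^n$,
\item $h$ changes distances by at most $\tau r$,
\item every $v\in V$ with $\|v\|\le r$ is within $\tau r$ of $h(Z)$.
\end{itemize}
Put $R=12\sqrt n$. The three theorems rest on the next proposition, which is proved in Sections~2--4.

\begin{proposition}\label{prop}
For any $\delta_0,C_0>0$ there are $\delta,\eps_0,c_0>0$ and a function $J:\,]0,1[\,\to\mathbb N$ with the following property. Let $\mu$ be a Borel measure on a separable metric space $X$, let $K\subset X$ be compact, $r_0>0$ and $r_*:K\to[0,r_0]$. Assume that
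\begin{itemize}
\item[\rm(i)] $d(K)\le r_0/4$ and $\mu(K)\ge\delta_0r_0^n$,
\item[\rm(ii)] $\mu(B(x,r))\le C_0r^n$ for all $x\in X$ and $r>0$,
\item[\rm(iii)] $\int_{r_*(x)}^{4Rr_0}\iota_\delta(x,r)\,dr/r\le\eps_0$ for all $x\in K$.
\end{itemize}
Then there is $x\in K$ such that $\mu(B(x,r))\ge c_0r^n$ for all $r\in\,]r_*(x),r_0]$, and for every $\tau\in\,]0,1[$ the radii $r\in\,]r_*(x),r_0]$ for which $\mu$ is not $\tau$-flat at $(x,r)$ can be covered by $J(\tau)$ intervals of the form $[t,2t]$.
\end{proposition}

One good point is enough, because our hypotheses pass to subsets. We find it by following a nested sequence of sets along which a corrected density increases. The model is the elementary fact that a bounded dyadic martingale has finite variation along a path that always moves to the larger value.

We first relate $\kappa$ to $\iota$. Ramsey's theorem and the positivity of $\Gamma$ on regular simplices give the following fact.
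\begin{itemize}
\item[(R)] For each $\eps>0$ there are $k\in\mathbb N$ and $c>0$ such that any $k$ points with mutual distances in $[\eps,1]$ include $n+2$ points with $\Gamma\ge c$.
\end{itemize}

Let $k\ge1$ and suppose that $\Gamma(x_0,\dotsc,x_k)\ne0$. Let $G$ be the matrix defining this determinant, write $G(v)=v\cdot Gv$, and put
\begin{gather*}
\Phi y=G^{-1}\Bigl(\tfrac12\bigl(d(x_0,x_i)^2+d(x_0,y)^2-d(x_i,y)^2\bigr)\Bigr)_{i=1}^k\in\R^k,\\
s(y,z)=d(y,z)^2-G(\Phi y-\Phi z).
\end{gather*}
The points $\Phi x_i$ are the vertices of the standard simplex, and the Schur complement formula gives
\begin{equation}\label{schur}
s(x_i,y)=\Gamma(x_0,\dotsc,x_k,y)/\det G,\qquad i=0,\dotsc,k.
\end{equation}
For $w_1,\dotsc,w_k,p\in\R^k$ let $[w,p]=\det(w_2-w_1,\dotsc,w_k-w_1,p-w_1)$. Let $\Gamma_G(w)$ be the Gram determinant of $w_2-w_1,\dotsc,w_k-w_1$ with respect to $G$, and set
\[ \Pi(w,p,p',s)=\det G\,[w,p][w,p']-s\,\Gamma_G(w)/4. \]
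The Gram determinant of $k+1$ vectors in $\R^k$ vanishes. Expanding it in one symmetric pair of entries, we get
\begin{equation}\label{expand}
\Gamma(y_1,\dotsc,y_k,y,z)=s(y,z)\,\Pi\bigl((\Phi y_i)_i,\Phi y,\Phi z,s(y,z)\bigr)+O\Bigl({\sum}'|s|\Bigr).
\end{equation}
Here the sum is over all pairs of the $k+2$ points except $\{y,z\}$, and the implied constant is uniform while the distances and $G^{-1}$ stay bounded.

When $(y_1,\dotsc,y_k)$ is $(x_0,\dotsc,x_k)$ with $x_i$ omitted, the factor $\Pi$ becomes
\[ \Pi_i(y,z)=\det G\,\ell_i(y)\ell_i(z)-A_is(y,z)/4, \]
where $\ell_i(y)$ are the barycentric coordinates of $\Phi y$ and $A_i=\Gamma(y_1,\dotsc,y_k)$. Hence
\begin{equation}\label{elim}
A_j\Pi_i(y,z)-A_i\Pi_j(y,z)=\det G\,\bigl(A_j\ell_i(y)\ell_i(z)-A_i\ell_j(y)\ell_j(z)\bigr).
\end{equation}
Given $y$, choose $i$ with $|\ell_i(y)|\ge1/(k+1)$ and any $j\ne i$. If $G$ is positive definite, the right-hand side is then a nonzero affine function of $\Phi z$.

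The next lemma is a relative of Menger's embedding theorem \cite{Men}.

\begin{lemma}\label{lezero}
Let $Y$ be a metric space with $\Gamma=0$ on $Y^{n+2}$. Then bounded subsets of $Y$ are totally bounded and $Y$ is $n$-rectifiable. If $Y$ is the support of a probability measure $m$ with $m(B(y,r))\le Cr^n$ for all $y$ and $r$, then $Y$ is isometric to a subset of Euclidean $\R^n$ and $m$ is absolutely continuous.
\end{lemma}

\begin{proof}
The first claim follows from (R). We may assume that $Y$ has at least two points. Let $k\le n$ be the least integer such that $\Gamma=0$ on $Y^{k+2}$, and choose $x_0,\dotsc,x_k$ with $\Gamma\ne0$. By \eqref{schur} and \eqref{expand}, $s(y,z)\Pi_i(y,z)=0$ for all $y,z$ and $i$. For each $y_0$ some $\Pi_i(y_0,y_0)$ is nonzero. Thus $d(y,z)^2=G(\Phi y-\Phi z)$ for $y,z$ near $y_0$. Discarding the negative part of $G$, we see that $Y$ is locally a Lipschitz image of a subset of $\R^l$, where $l\le n$ is the number of positive eigenvalues of $G$. As $Y$ is separable, it is $n$-rectifiable.

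If $m$ exists, then $\Hn(Y)>0$, so $l=k=n$ and $G$ is positive definite. The local isometry and the growth bound show that the image measure $\Phi_\#m$ is absolutely continuous. Fix $y$. If $s(y,z)\ne0$, all $\Pi_i(y,z)$ vanish, and by \eqref{elim} $\Phi z$ lies in a hyperplane depending only on $y$. So $s(y,\cdot)=0$ almost everywhere, and everywhere by continuity.
\end{proof}

\begin{lemma}\label{lelin}
For each $C_0$ there is $C$ such that the following holds. If $Y$ is separable, $d(Y)\le1$, and $m$ is a Borel probability measure on $Y$ with $m(B(y,r))\le C_0r^n$ for all $y$ and $r$, then some continuous $f:Y\to\R^n$ satisfies
\[ \iint\bigl|d(y,z)^2-|f(y)-f(z)|^2\bigr|\,dm\,y\,dm\,z\le C\int|\Gamma|\,dm^{n+2}. \]
\end{lemma}

\begin{proof}
Suppose that the claim fails with $C=j$ for $(Y_j,m_j)$, $j=1,2,\dotsc$. We may take $Y_j$ complete. Testing $f=0$ shows that $\gamma_j=\int|\Gamma|\,dm_j^{n+2}\to0$.

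Given $\eps>0$, take $k$ from (R). For large $j$ we have
\[ m_j\{y:m_j(B(y,\eps))\le\eps/2k\}\le\eps. \]
Otherwise $k$ independent random points would be $\eps$-separated with probability at least $(\eps/2)^k$, and $\gamma_j$ would not tend to zero. For spaces of bounded diameter this estimate is the criterion for Gromov--Prokhorov precompactness \cite[Proposition 7.1, Lemma 5.8]{GPW}. So, along a subsequence, all $Y_j$ embed isometrically in one complete separable space in which $m_j\to m$ weakly. By Lemma~\ref{lezero}, the support $Y$ of $m$ is a compact subset of $\R^n$ and $m$ is absolutely continuous.

Fix the vertices of a nondegenerate simplex in $Y$. Consider the tuples $(x_0,\dotsc,x_n)\in Y_j^{n+1}$ lying within a small fixed distance of these vertices and within distance $o(1)$ of $Y$. They have $G\ge c\,\mathrm{Id}$, and their measure is bounded below. By Chebyshev's inequality we can choose one for which
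\[ e(y,z)=|\Gamma(x_0,\dotsc,x_n,y)|+|\Gamma(x_0,\dotsc,x_n,z)|+\sum_i|\Gamma((x_l)_{l\ne i},y,z)| \]
satisfies $\iint e\,dm_j^2\le C\gamma_j$. Along a subsequence these tuples converge to a simplex in $Y$, so the measures $\Phi_\#m_j$ converge weakly to an absolutely continuous measure. Consequently, for any compact family of nonzero polynomials of bounded degree on $\R^n$ or $(\R^n)^n$, the corresponding measure of $\{|\text{polynomial}|<\eta\}$ is uniformly small when $\eta$ is small and $j$ is large.

Call $(y,z)$ good if $\max_i|\Pi_i(y,z)|\ge\eta$. For good pairs, \eqref{schur} and \eqref{expand} give $|s(y,z)|\le Ce(y,z)/\eta$. By \eqref{elim}, for each $y$ the set of $z$ such that $(y,z)$ is not good has uniformly small measure.

The polynomial $w\mapsto\Pi(w,p,p',s)$ never vanishes identically. Indeed, let $w$ span a hyperplane, which contains $p$ if $s\ne0$ and avoids $p$ and $p'$ if $s=0$. We can therefore fix $\eta$ so that, for large $j$ and \emph{every} pair $(y,z)$, at least half of the tuples $(y_1,\dotsc,y_n)$ have two properties: all pairs in the sum of \eqref{expand} are good, and $|\Pi|\ge\eta$. For these tuples
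\[ |s(y,z)|\le C|\Gamma(y_1,\dotsc,y_n,y,z)|+C{\sum}'e. \]
Averaging over them and integrating in $y,z$ gives $\iint|s|\,dm_j^2\le C\gamma_j$. With $f=G^{1/2}\Phi$ this is a contradiction.
\end{proof}

If $\mu$ satisfies (ii), Lemma~\ref{lelin} gives
$\iota_\delta(x,r)\le Cr^{-(n+1)(n+2)-n}\int_{B(x,r)^{n+2}}|\Gamma|\,d\mu^{n+2}$, with $C$ depending on $n$, $\delta$ and $C_0$. By Fubini's theorem and (ii),
\begin{equation}\label{ki}
\int_{B(x_0,r_0)}\int_0^{r_0}\iota_\delta(x,r)\,\frac{dr}r\,d\mu x\le C\int_{B(x_0,2r_0)^{n+2}}\kappa\,d\mu^{n+2}.
\end{equation}

We need two known criteria. The first is a special case of \cite[Theorem 1.1]{Bate}.

\begin{theorem}[Bate]\label{thmB}
Let $X$ be complete, $\mu=\Hn$ and $\mu(X)<\infty$. Suppose that at almost every $x$ we have $\liminf_{r\to0}r^{-n}\mu(B(x,r))>0$, and that for each $\tau>0$ the measure $\mu$ is $\tau$-flat at $(x,r)$ for all small $r$. Then $X$ is $n$-rectifiable.
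\end{theorem}

Let $\xi(x,r)$ be the infimum of the $\tau$ for which $B(x,r)$ can be mapped into a ball of radius $r$ in an $n$-dimensional normed space, with $\tau r$-dense image and with distances changed by at most $\tau r$. The second criterion is \cite[Theorem A]{BHS}. It is used only for Theorem~\ref{thm3}.

\begin{theorem}[Bate, Hyde, Schul]\label{thmBHS}
An Ahlfors $n$-regular metric space is uniformly $n$-rectifiable if and only if for each $\tau>0$ the set $\{(x,r):\xi(x,r)>\tau\}$ has $d\Hn x\,dr/r$-measure at most $C(\tau)r_0^n$ in every box $B(x_0,r_0)\times\,]0,r_0[$ with $r_0<d(X)$.
\end{theorem}

We now deduce Theorems~\ref{thm1}--\ref{thm3} from Proposition~\ref{prop}. The passage to a small dense piece in the first proof is as in \cite{Leg,Hah}.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Passing to the completion, we may assume that $X$ is complete. The functions $\iota_\delta$ are upper semicontinuous, so the set in question is Borel. On the part of it where the upper density exceeds $t$ we have $t\Hn\le C\mu$, by the density theorems \cite[2.10.19]{Fed}. By the same theorems the set is covered, up to an $\Hn$-null set, by countably many compact sets $E$ with $d(E)\le1$ and the following properties: $\Hn|_E\le C\mu$, the measure $\Hn|_E$ satisfies (ii), and either the integral in (a) is bounded on $E$ or (b) holds on $E$. Both alternatives pass from $\mu$ to $\Hn|_E$. So we may assume that $X=E$ and $\mu=\Hn$. By \eqref{ki}, (b) holds almost everywhere in either case.

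Let $X'$ be the set of points satisfying the hypotheses of Theorem~\ref{thmB}. If $x$ is a limit of points $x'$ such that $\mu$ is $\tau$-flat at $(x',2r)$, then $\mu$ is $C\tau$-flat at $(x,r)$. It follows that $X'$ is Borel. Suppose that $\mu(X\setminus X')>0$.

There is $\delta_0=\delta_0(n)>0$ such that every Borel set $K'$ of positive measure contains a point $z$ with $\mu(K'\cap B(z,r_0/8))\ge\delta_0r_0^n$ for arbitrarily small $r_0$. Take $\delta$ and $\eps_0$ from Proposition~\ref{prop}. By (b) there are $r_1>0$ and a compact set $K'\subset X\setminus X'$ of positive measure on which $\int_0^{r_1}\iota_\delta\,dr/r\le\eps_0$. Apply the proposition to $K=K'\cap B(z,r_0/8)$, with $4Rr_0\le r_1$ and $r_*=0$. It yields a point of $K\cap X'$, a contradiction. So Theorem~\ref{thmB} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $F_i(z_0,\dotsc,z_{i-1})$ be the iterated integral of $\kappa$ over the remaining variables. Thus $F_0=\M(X)$ and $F_{n+2}=\kappa$. By Fatou's lemma each $F_i$ is lower semicontinuous.

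If $X$ were not separable, it would contain an uncountable bounded separated set $S$. Uncountable subsets of $S$ have infinite measure. So if $F_i(z_0,\dotsc,z_{i-1})<\infty$, then $F_{i+1}(z_0,\dotsc,z_{i-1},z)=0$ for all but countably many $z\in S$. We could then choose inductively an infinite sequence of distinct points of $S$ such that all $F_i$, $i\ge1$, vanish on its increasing tuples. This contradicts (R).

Hence $X$ is separable, and the union $X_0$ of all open null sets is null. Each set $\{F_1>1/k\}$ has finite measure, and it is $n$-rectifiable by Theorem~\ref{thm2}(a) applied to $\Hn$ on that set. Let $Y=\{F_1=0\}\setminus X_0$. If $F_i(z_0,\dotsc,z_{i-1})=0$, the set $\{z:F_{i+1}(z_0,\dotsc,z_{i-1},z)>0\}$ is open and null, so it misses $Y$. Thus $\Gamma=0$ on $Y^{n+2}$, and $Y$ is $n$-rectifiable by Lemma~\ref{lezero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
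By \eqref{ki} it suffices to treat the second hypothesis. We use a stopping time argument in the manner of \cite{DS}. Fix a system of dyadic cubes $Q$ with side lengths $\ell(Q)=2^{-j}$, $d(Q)\le C_1\ell(Q)$ and $\mu(Q)\ge\ell(Q)^n/C_1$ (see \cite[Section 2]{FV}). Put
\[ I(Q)=\sup\{\iota(x,r):x\in Q,\ \ell(Q)\le r\le16RC_1\ell(Q)\}. \]
By \eqref{mono}, $\sum_{Q\subset Q_0}I(Q)\mu(Q)\le C\mu(Q_0)$ for every cube $Q_0$.

Fix $\tau>0$. Call $Q$ bad if $\xi(x,r)>\tau$ for some $x\in Q$ and $r\in[\ell(Q),2\ell(Q)]$. By regularity, the set $Z$ in the definition of $\tau'$-flatness at $(x',r')$ is $C\tau'^{1/n}r'$-dense in $B(x',r'/2)$. Hence there are $\tau'>0$ and $C'$ such that, if $Q$ is bad, $\mu$ is not $\tau'$-flat at $(x',C'\ell(Q))$ for any $x'\in Q$.

Let $\eps$ be small and $J'$ large. Given a cube $T$, stop at the maximal cubes $Q\subset T$ such that either $\sum_{Q\subset Q'\subset T}I(Q')>\eps$ (first kind), or this fails and more than $J'$ of these cubes $Q'$ are bad (second kind). The cubes of the second kind cover at most half of $T$. Otherwise, apply Proposition~\ref{prop} to a compact subset $K$ of their union with $\mu(K)\ge\mu(T)/2$, with $r_0=4C_1\ell(T)$ and with $r_*=\ell(Q)$ on $K\cap Q$. Condition (iii) holds if $\eps$ is small, and the conclusion is false if $J'$ is large compared with $J(\tau')$.

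Let $\mathcal T(T)$ consist of the subcubes of $T$ that are not strict descendants of a stopping cube. The cubes of the first kind have total measure at most $\eps^{-1}\sum_{Q\in\mathcal T(T)}I(Q)\mu(Q)$. The bad cubes in $\mathcal T(T)$ have measures summing to at most $(J'+1)\mu(T)$. Start with $T=Q_0$ and repeat the construction in the children of the stopping cubes. If $m_i$ is the total measure of the cubes $T$ of generation $i$, then $m_{i+1}\le m_i/2+b_i$, where $\sum b_i\le C\eps^{-1}\mu(Q_0)$. Hence $\sum_{Q\subset Q_0\text{ bad}}\mu(Q)\le C(\tau)\mu(Q_0)$, and Theorem~\ref{thmBHS} applies.
\end{proof}

We turn to the converse, which is treated in Section~5. For $n=1$, Hahlomaa \cite{Hah} characterized rectifiable spaces as countable unions of sets on which $\partial/d^3$ is integrable, using results of Schul \cite{Sch1,Sch2}. No decomposition is needed for the pointwise condition.

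\begin{theorem}\label{thm4}
Let $n=1$ and let $\mu$ be a finite Borel measure on a separable metric space $X$. Condition {\rm(a)} of Theorem~\ref{thm2} holds at $\mathcal H^1$-almost every point of every $1$-rectifiable subset of $X$. In particular, if $\mathcal H^1(X)<\infty$, then $X$ is $1$-rectifiable if and only if {\rm(a)} holds almost everywhere for $\mu=\mathcal H^1$.
\end{theorem}

One would like such a characterization in every dimension, perhaps with a better integrand. Let $m\ge2$, and let $\mathcal K\ge0$ be a Lipschitz function on the distance matrices of $m$-tuples of diameter one. We call
\[ \mathcal K\bigl((d(z_i,z_j)/\Delta)_{i,j}\bigr)\,\Delta^{-n(m-1)},\qquad \Delta=d(\{z_1,\dotsc,z_m\}), \]
a \emph{Lipschitz curvature integrand}. Both $\kappa$ and, for $n=1$, $\partial/d^3$ are of this form.

\begin{theorem}\label{thm5}
Let $\iota$ be defined with $\mu=\Hn$.
\begin{itemize}
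\item[\rm(i)] There is a compact Ahlfors $n$-regular space $Y$ with no $n$-rectifiable subset of positive measure and with $\iota(x,r)\le C/\log(1/r)$ for all $x\in Y$ and $r<1/2$.
\item[\rm(ii)] Let $n\ge2$. If a Lipschitz curvature integrand has finite integral over some set of positive measure in each $n$-dimensional normed space, then it has finite integral over $Y$.
\item[\rm(iii)] Let $n\ge2$. There is a space bi-Lipschitz equivalent to $[0,1]^n$ in which $\int_0^1\iota(x,r)\,dr/r=\infty$ on a set of positive measure.
\end{itemize}
\end{theorem}

By (i), $\iota$ cannot be replaced by $\iota^p$ with $p>1$ in Theorems~\ref{thm2} and~\ref{thm3}. For $n\ge2$, neither a Lipschitz curvature integrand nor a power of $\iota$ characterizes rectifiability. We do not settle the question, raised in \cite{BHS}, of finding some other square function that characterizes uniform rectifiability in metric spaces.

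\section{Preliminaries of the proof of Proposition~\ref{prop}}

Let $U(p,r)$ be the closed Euclidean ball in $\R^n$, and put $U_r=U(0,r)$ and $U=U_1$. Lebesgue measure is denoted by $\Leb$. Let $\NN$ be the compact set of norms with $|v|/2\le N(v)\le2\sqrt n|v|$. By John's theorem every $n$-dimensional normed space is isometric to some $(\R^n,N)$ with $|v|\le N(v)\le\sqrt n|v|$. Set
\[ s=1/(64\sqrt n),\qquad\sigma=s^2/12,\qquad U'=U_{1-3\sigma}. \]
In the first three lemmas the constants $C$ and $c$ depend only on $n$.

\begin{lemma}\label{letri}
If $N\in\NN$, $p\in U$ and $w\in\R^n$, then
\[ \int_{U'}|N(p-q+w)^2-N(p-q)^2|\,dq\ge c|w|. \]
\end{lemma}

\begin{proof}
The points $v=p-q$ fill the ball $U(p,1-s^2/4)$. We find in it a ball of radius $s^2/8$ on which $|N(v+w)^2-N(v)^2|\ge s|w|/16$. Note that $N\le s/16$ on $U_{2s^2}$.

If $|w|>s/2$, take the centre $s^2p$. Then $N(v)\le|w|/8$ and $N(v+w)\ge3|w|/8$.

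If $0<|w|\le s/2$, choose $e=\pm w/|w|$ with $e\cdot p\ge0$, and take the centre $s^2p+se$. Its distance from $p$ is at most $(1-s^2+s^4)^{1/2}\le1-3s^2/8$. For $v$ in this ball, the convex function $\phi(u)=N(v+ue)$ satisfies $\phi(-s)\le s/16$ and $\phi(-s/2)\ge3s/16$. So on $[-s/2,\infty[$ it is at least $3s/16$ and has slope at least $1/4$.
\end{proof}

Fix a radial function $\Psi$, the square of a smooth function, which is positive exactly where $|p|<1-\sigma$ and has integral one. Put $\Psi_\lambda(p)=\lambda^{-n}\Psi(p/\lambda)$. For a signed measure $\varsigma$ let
\[ \|\varsigma\|_r=\sup\Bigl\{\int F\,d\varsigma:\text{$F$ is $1$-Lipschitz and vanishes outside $U_r$}\Bigr\}. \]
For a finite measure $\nu$ on $\R^n$ define
\begin{gather*}
\theta(\nu)=\int\Psi\,d\nu,\qquad b(\nu)=\|\nu-\theta(\nu)\Leb\|_{1/2},\qquad\beta(\nu)=\|\nu-\theta(\nu)\Leb\|_1,\\
P(\nu)=\theta(\nu)+\Lambda b(\nu)-\zeta\beta(\nu),
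\end{gather*}
with $\Lambda,\zeta\in\,]0,1[$ to be chosen. The numbers $b$ and $\beta$ are versions of Tolsa's $\alpha$-numbers \cite{Tol}. All four quantities depend only on $\nu|_U$ and have modulus at most $C\nu(U)$. They change by at most $C\int|f-g|\,dm$ when $f_\#m$ is replaced by $g_\#m$, and by at most $C\Delta$ when mass $\Delta$ is removed.

Given $0<\lambda\le\sigma/4$, let $\varsigma_y$ be $\lambda^{-n}$ times the image of $\varsigma$ under $p\mapsto(p-y)/\lambda$. Put
\[ \alpha(\nu)=\int\Psi(y)\,\|\nu_y-\theta(\nu)\Leb\|_1\,dy. \]

\begin{lemma}\label{leup}
There are positive $\Lambda$, $\zeta$, $c_1$ and $\lambda_0$, depending only on $n$, such that for $\lambda\le\lambda_0$ and every finite measure $\nu$ some $y\in U_{1-\sigma}$ satisfies
\[ P(\nu_y)\ge P(\nu)+c_1(\alpha(\nu)+\beta(\nu)). \]
Moreover $P(\nu)\ge c_1\nu(U)$ if $\nu$ is supported in $U_{1/2}$.
\end{lemma}

\begin{proof}
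Write $\theta,b,\beta,\alpha$ for the values at $\nu$. Let $\varsigma=\nu-\theta\Leb$, $\omega(y)=\|\varsigma_y\|_1$ and $\gamma(y)=\theta(\nu_y)-\theta=\Psi_\lambda*\varsigma(y)$. Put
\[ S_1=\int\Psi|\gamma|\,dy,\qquad S_2=\int\Psi(y)b(\nu_y)\,dy. \]

Let $F_y$ be almost optimal test functions for $\omega(y)$, piecewise constant in $y$. The function $\int_{U_{1-\lambda}}\lambda^{-n}F_y((\cdot-y)/\lambda)\,dy$ is $C/\lambda$-Lipschitz and vanishes outside $U$. Hence
\begin{equation}\label{f1}
\int_{U_{1-\lambda}}\omega\,dy\le C\beta/\lambda.
\end{equation}

Let $F$ be $1$-Lipschitz and vanish outside $U_{1-2\sigma}$, and put $F'=F-F*\Psi_\lambda$. Then $|F'|\le\lambda$ and $F'$ is $2$-Lipschitz. We have
\[ \int F'\,d\varsigma=\int\Bigl(\int F'(y+\lambda v)\Psi(v)\,d\varsigma_y(v)\Bigr)dy. \]
The inner integrand is $C\lambda$-Lipschitz, and it vanishes unless $y\in U_{1-3\sigma/2}$, where $\Psi\ge c$. Therefore
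\begin{equation}\label{f2}
\Bigl|\int F\,d\varsigma-\int F\gamma\,dy\Bigr|\le C\lambda\alpha.
\end{equation}
In particular $b\le C_1(S_1+\lambda\alpha)$, where $C_1\ge1$ depends only on $n$.

Splitting a test function by means of translates of $\Psi_{1/2}$ gives $\omega(y)\le C\int_{U_2}\|\varsigma_{y+\lambda w}\|_{1/2}\,dw$. Since $\sqrt\Psi$ is Lipschitz, $\Psi(y)\le2\Psi(y+\lambda w)+C\lambda^2$ for $w\in U_2$. Also $\|\varsigma_z\|_{1/2}$ is at most $b(\nu_z)+C|\gamma(z)|$ and at most $\omega(z)$. Using \eqref{f1} for the term with $\lambda^2$ and increasing $C_1$, we get
\[ \alpha\le C_1(S_1+S_2+\lambda\beta). \]
Next, $\int\Psi\,d\varsigma=0$ and $\Psi*\Psi_\lambda-\Psi$ is $C\lambda$-Lipschitz, so $|\int\Psi\gamma\,dy|\le C\lambda\beta$. Finally, $\beta(\nu_y)\le C\omega(y)$.

The weight $\Psi(2+\operatorname{sgn}\gamma)$ has total mass between $1$ and $3$, and the estimates above give
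\[ \int\Psi(y)(2+\operatorname{sgn}\gamma(y))(P(\nu_y)-\theta)\,dy\ge S_1+\Lambda S_2-C\zeta\alpha-C\lambda\beta. \]
Take $\Lambda=1/(6C_1)$. Then
\[ S_1+\Lambda S_2\ge\tfrac12S_1+\Lambda(S_1+S_2)\ge3\Lambda b+(\Lambda/C_1-\lambda)\alpha-\lambda\beta. \]
If $\zeta$ and $\lambda$ are small, the integral is thus at least $3\Lambda b+c\alpha-C\lambda\beta$. So some $y\in U_{1-\sigma}$ has
\[ P(\nu_y)\ge\theta+\Lambda b+c\alpha/3-C\lambda\beta=P(\nu)+c\alpha/3+(\zeta-C\lambda)\beta. \]
We take $\lambda_0$ small compared with $\zeta$. The last claim holds for small $\zeta$ because $\Psi\ge c$ on $U_{1/2}$.
\end{proof}

Fix now $a,M>0$. Let $\rho(\nu)$ be the infimum of $\int|p-q|\,d\pi(p,q)$ over the measures $\pi$ whose first marginal is at most $\nu$ and whose second marginal is $\frac a2\Leb|_{U'}$. If there is no such $\pi$, put $\rho(\nu)=\infty$.

\begin{lemma}\label{lecoup}
For each $\lambda\le\lambda_0$ there is $\beta_1=\beta_1(n,a,\lambda)>0$ such that $\rho(\nu)\le C\lambda\alpha(\nu)$ whenever $\theta(\nu)\ge a$ and $\beta(\nu)\le\beta_1$.
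\end{lemma}

\begin{proof}
We keep the notation of the last proof. Let $0\le\chi\le1$ be a fixed Lipschitz function equal to $1$ on $U'$ and supported in $U_{1-2\sigma}$. On its support $|\gamma|\le C\lambda^{-n-1}\beta\le a/4$. Put $\nu_1=\chi\nu$ and $\nu_2=\chi(\theta+\gamma)\Leb$. By \eqref{f2}, $|\int F\,d(\nu_1-\nu_2)|\le C\lambda\alpha$ for all $1$-Lipschitz $F$ with $|F|\le1$ on $U$. In particular the masses differ by at most $C\lambda\alpha$, which is at most $C\beta_1$ by \eqref{f1}. So, if $\beta_1$ is small, a multiple $k\nu_2$ with $k\ge2/3$ has the same mass as $\nu_1$. By Kantorovich--Rubinstein duality, $\nu_1$ and $k\nu_2$ have a coupling of cost at most $C\lambda\alpha$. Since $k\nu_2\ge\frac a2\Leb|_{U'}$, a part of this coupling is admissible for $\rho$.
\end{proof}

The next lemma compares two charts. The linear dependence on $D$ is essential. The proof is modelled on the compactness proof of Korn's inequality.

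\begin{lemma}\label{lerig}
There is $C_2=C_2(n,a,M)$ such that for every $\eta>0$ there is $\beta_0>0$ with the following property. Let $(\Omega,m)$ be a measure space with $m(\Omega)\le M$, let $N\in\NN$, and let $V$ be an $n$-dimensional normed space. Let $f:\Omega\to U$ and $f':\Omega\to V$ be measurable with $\|f'\|\le3R$. Assume that $\theta(f_\#m)\ge a$, $\beta(f_\#m)\le\beta_0$ and
\[ \iint\bigl|N(f(x)-f(y))^2-\|f'(x)-f'(y)\|^2\bigr|\,dm\,x\,dm\,y\le D,\qquad0<D\le\beta_0. \]
Then there is an affine bijection $T:V\to\R^n$ such that $g=T\circ f'$ and the norm $\tilde N$ that makes $T$ an isometry satisfy
\[ t:=\int|f-g|\,dm+\int_U|N^2-\tilde N^2|\,dv\le\eta,\qquad t\le C_2\bigl(D+\min\{\rho(f_\#m),\rho(g_\#m)\}\bigr). \]
\end{lemma}

\begin{proof}
Choose $T$ with $t=t(T)\le\inf_{T'}t(T')+D$. We consider a sequence of data with $\beta_0\to0$, omit its index, and pass to subsequences freely.

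We first show that $t\to0$. Identify $V$ with $(\R^n,N')$, where $N'\in\NN$. Both norms converge, and the measures $(f,f')_\#m$ converge weakly. The first marginal of the limit is a positive multiple of $\Leb$ in the interior of $U$. As $D\to0$, the support of the limit is the graph of a map on $U$ which is an isometry for the limit norms. By invariance of domain this map sends the interior of $U$ onto an open set. Mankiewicz's theorem \cite{Man} says that an isometry between connected open subsets of normed spaces extends to an affine isometry. The inverse $T'$ of the extension has $t(T')\to0$, and so $t\to0$.

It remains to derive a contradiction from
\[ D+\min\{\rho(f_\#m),\rho(g_\#m)\}=o(t). \]
Put $E=N^2$, $H=\tilde N^2$, $h=E-H$ and $u=f-g$. The convex functions $E$ and $H$ converge locally uniformly to a common limit $E_\infty$. Their gradients are locally bounded and converge to $\Xi=\nabla E_\infty$ in $L^1_{\rm loc}$. The maps $g$ are uniformly bounded. By homogeneity, the $L^1$-norm of $h$ on any fixed ball is $O(t)$.

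There is a measure $\pi$ on $\Omega\times U'$, with first marginal at most $m$ and second marginal $\frac a2\Leb|_{U'}$, such that either $\int|g(y)-q|\,d\pi=o(t)$ or $\int|f(y)-q|\,d\pi=o(t)$. Let $j=1$ in the first case and $j=0$ in the second. Writing $v=f(x)-q$, we obtain
\begin{equation}\label{r1}
\iint\bigl|E(v-ju(y))-H(v-u(x)+(1-j)u(y))\bigr|\,d\pi(y,q)\,dm\,x=o(t).
\end{equation}
Denote the inner integral by $e(x)$. Removing $u(y)$ from the arguments and replacing $H$ by $E$ changes it by $O(t)$. Hence Lemma~\ref{letri} gives $|u(x)|\le C(e(x)+t)$. Let $u^*=u$ where $e\le t$, and $u^*=0$ elsewhere. Then $|u^*|\le Ct$ and $\int|u-u^*|\,dm=o(t)$, so \eqref{r1} holds with $u^*$ in place of $u$.

For $\phi=E$ or $H$ and $r\le1$ we have
\begin{equation}\label{r2}
\int_{U_2}\sup_{|w|\le r}|\phi(v+w)-\phi(v)-\nabla\phi(v)\cdot w|\,dv\le Cr^2.
\end{equation}
Indeed, the remainder is nonnegative and convex in $w$. Its supremum is therefore at most $\sum_i(\phi(v+\sqrt nre_i)+\phi(v-\sqrt nre_i)-2\phi(v))$. Integrate this against a smooth cutoff function and move the second differences to the cutoff.

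Let $\bar u(q)$ be the conditional expectation of $u^*(y)$ given $q$ under $\pi$. From \eqref{r1}, \eqref{r2} and Jensen's inequality we get
\begin{equation}\label{r3}
\int\!\!\int_{U'}\bigl|h(f(x)-q)+\Xi(f(x)-q)\cdot(u^*(x)-\bar u(q))\bigr|\,dq\,dm\,x=o(t).
\end{equation}
There is $x$ with $f(x)\in U_{1/4}$ for which the inner integral is $o(t)$. This shows that the functions $h/t$ are uniformly integrable on $U_{1/4}$, and by homogeneity on $U_2$.

By Lemma~\ref{letri}, $\int_{U'}|\Xi(p-q)\cdot w|\,dq\ge c|w|$ for $p\in U$. So the matrices
$\mathbf A(p)=\int_{U'}(\Xi\otimes\Xi)(p-q)\,dq$, which depend continuously on $p$, are invertible on $U$. The functions
\[ p\mapsto t^{-1}\mathbf A(p)^{-1}\int_{U'}\Xi(p-q)\bigl(\Xi(p-q)\cdot\bar u(q)-h(p-q)\bigr)\,dq \]
are bounded and equicontinuous on $U$. We may assume that they converge uniformly to a continuous function $\psi$. Multiplying the expression inside the absolute value in \eqref{r3} by $\Xi(f(x)-q)$ and integrating in $q$, we find
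\begin{equation}\label{r4}
\int|u-t\,\psi\circ f|\,dm=o(t).
\end{equation}
Since $\int|f(y)-q|\,d\pi\to0$, it follows that $\bar u/t\to\psi$ in $L^1(U')$. By \eqref{r3}, the equicontinuous functions
\[ I(p)=\int_{U'}\bigl|h(p-q)/t+\Xi(p-q)\cdot(\psi(p)-\psi(q))\bigr|\,dq \]
satisfy $\int I\,d(f_\#m)\to0$. Hence they tend to zero uniformly on $U$. Taking $p=0$ and using homogeneity, we see that $h/t$ converges in $L^1(U_2)$ to a $2$-homogeneous function $k$. Moreover, for every $p\in U$,
\begin{equation}\label{r5}
k(p-q)+\Xi(p-q)\cdot(\psi(p)-\psi(q))=0\quad\text{for almost every $q\in U'$.}
\end{equation}

We claim that $\psi$ is affine. A mollification $\psi_*$ of $\psi$ satisfies \eqref{r5} for $p,q$ in a ball slightly smaller than $U'$. Letting $p-q\to0$ along rays gives $\Xi(v)\cdot D\psi_*(q)v=-k(v)$ for almost every $v$. Thus $S'=D\psi_*(q)-D\psi_*(0)$ satisfies $\nabla E_\infty(v)\cdot S'v=0$ almost everywhere, and the maps $e^{rS'}$, $r\in\R$, preserve $E_\infty$. They then preserve the John ellipsoid of $\{E_\infty\le1\}$, so $S'$ is antisymmetric for a fixed inner product. A smooth vector field with antisymmetric derivative on a ball is affine. Hence $\psi(p)=Sp+w$ on $U'$, and $k(v)=-\Xi(v)\cdot Sv$. By \eqref{r5} and the invertibility of $\mathbf A(p)$, the formula for $\psi$ holds on all of $U$. We use it to extend $\psi$ to $\R^n$.

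Finally let $T'=(\mathrm{id}+t\psi)\circ T$. By \eqref{r4}, $\int|f-T'\circ f'|\,dm=o(t)$. By \eqref{r2}, in $L^1(U)$,
\[ E(v)-H((\mathrm{Id}+tS)^{-1}v)=h(v)+t\,\Xi(v)\cdot Sv+o(t)=o(t). \]
So $t(T')=o(t)$, which contradicts $t\le t(T')+D$.
\end{proof}

For a Borel map $f$ from $W\subset X$ to a normed space put
\[ D(W,f,r)=r^{-2n}\iint_{W^2}\bigl|r^{-2}d(y,z)^2-\|f(y)-f(z)\|^2\bigr|\,d\mu y\,d\mu z. \]

\begin{lemma}\label{letrunc}
Let $d(W)\le2Rr$ and $L^{-1}r^n\le\mu(W)\le Lr^n$. If $f:W\to V$ gives the value $I$ in \eqref{iota}, then some $f':W\to V$ satisfies $\|f'\|\le3R$ and $D(W,f',r)\le C(n,L)I$. If $d(W)\le r/4$, we can replace $3R$ by $1/2$.
\end{lemma}

\begin{proof}
Choose $y\in W$ for which the integral in $z$ in \eqref{iota} is at most its mean, and translate so that $f(y)=0$. The set where $\|f\|$ exceeds the required bound has measure at most $CIr^n$. Redefine $f$ to be zero there. For a bounded map the truncation in \eqref{iota} matters only up to a constant factor.
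\end{proof}

\section{Construction of the charts}

Assume the hypotheses of Proposition~\ref{prop}. Put $a=c_1\delta_0/4$ and $M=C_0R^n$. Constants $C$ and $c$ now depend on $n$, $\delta_0$ and $C_0$, while $C_\lambda$ may also depend on $\lambda$. Choose $\eta_0=\eta_0(n)>0$ so that $N\in\NN$ whenever $N$ is a norm and $\int_U|N^2-N_0^2|\le2\eta_0$ for some norm $N_0$ with $|v|\le N_0(v)\le\sqrt n|v|$. The small parameters are chosen in the order
\[ \lambda,\quad\eta\le\eta_0,\quad\beta_0,\quad\eps_1,\quad\eps\le\eps_1,\quad\eps_0, \]
where $\beta_0$ is at most the number given by Lemma~\ref{lerig}.

Let $r_k=\lambda^kr_0$. We construct Borel sets $K=A_0\supset A_1\supset\dotsb$ with $d(A_k)\le Rr_k$, norms $N_k\in\NN$, and Borel maps $f_k$ from $A_k$ to $U\subset(\R^n,N_k)$. We write
\[ \nu_k=r_k^{-n}(f_k)_\#(\mu|_{A_k}),\qquad P_k=P(\nu_k),\qquad\beta^k=\beta(\nu_k),\qquad D_k=D(A_k,f_k,r_k). \]
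By (ii), $\nu_k$ has mass at most $M$, so $P_k\le C$. Let $W_k$ be the closed $r_k$-neighbourhood of $A_k$, and put
\[ \iota_k=\iota(W_k,r_k)+2^{-k-2}\eps. \]
The construction stops at the first $k$ with $\iota_0+\dots+\iota_k>\eps$. Call this index $k_1$, and put $k_1=\infty$ if there is none.

By (i), Lemma~\ref{letrunc} and John's theorem, there are a norm $N_0$ with $|v|\le N_0(v)\le\sqrt n|v|$ and a map $f_0:K\to U_{1/2}$ with $D_0\le C\iota_0$. By Lemma~\ref{leup}, $P_0\ge4a$.

Let $k<k_1$. Step $j$ will produce a number $t_j\ge\int_U|N_{j+1}^2-N_j^2|$. We assume by induction that
\begin{equation}\label{H}
P_k\ge3a,\qquad\sum_{j<k}t_j\le\eta_0,\qquad\sum_{j\le k}D_j\le\eps_1.
\end{equation}
In particular $\mu(A_k)\ge cr_k^n$. We first define a map $g_k$ from $A_k$ to a normed space $(\R^n,N_{k+1})$. In both cases below we write $\tilde\nu_k=r_k^{-n}(g_k)_\#(\mu|_{A_k})$ and $\alpha_k=\alpha(\tilde\nu_k)$.

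If $\beta^k>\beta_0$, we keep the chart: $g_k=f_k$, $N_{k+1}=N_k$ and $t_k=0$.

If $\beta^k\le\beta_0$, we renew it. Now $\theta(\nu_k)\ge P_k-\beta^k\ge2a$. Lemma~\ref{letrunc} gives $f':W_k\to V$ with $\|f'\|\le3R$ and $D(W_k,f',r_k)\le C\iota_k$. Apply Lemma~\ref{lerig} to $m=r_k^{-n}\mu|_{A_k}$, $f_k$ and $f'$, with $D=D_k+C\iota_k\le\beta_0$. Put $g_k=T\circ f'$, $N_{k+1}=\tilde N$ and $t_k=t\le\eta$. Then $N_{k+1}\in\NN$, the map $g_k$ is defined on all of $W_k$, and
\begin{equation}\label{gk}
D(W_k,g_k,r_k)\le C\iota_k.
\end{equation}
For small $\eta$ and $\beta_0$ we have $\theta(\tilde\nu_k)\ge a$ and $\beta(\tilde\nu_k)\le\beta_0+C\eta\le\beta_1$. So Lemmas~\ref{lecoup} and~\ref{lerig} give
\begin{equation}\label{tk}
t_k\le C(D_k+\iota_k+\lambda\alpha_k).
\end{equation}
This is trivially true also when the chart is kept.

Apply Lemma~\ref{leup} to $\tilde\nu_k$ to get $y\in U_{1-\sigma}$. The constant in \eqref{tk} does not depend on $\lambda$, so for small $\lambda$
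\begin{align*}
P((\tilde\nu_k)_y)&\ge P_k+c_1(\alpha_k+\beta^k)-Ct_k\\
&\ge P_k+\tfrac{c_1}2(\alpha_k+\beta^k)-C(D_k+\iota_k)\ge2a.
\end{align*}
Hence $A'=A_k\cap g_k^{-1}(U(y,\lambda))$ has measure at least $cr_{k+1}^n$. Write $\tilde D_k=D(A_k,g_k,r_k)$. For $z,z'\in A'$ we have $N_{k+1}(g_k(z)-g_k(z'))\le4\sqrt n\lambda$. So the integrand of $\tilde D_k$ is at least $\lambda^2$ if $d(z,z')>6\sqrt n\,r_{k+1}=Rr_{k+1}/2$. We can therefore choose $z'\in A'$ with
\[ \mu(A'\setminus B(z',Rr_{k+1}/2))\le C_\lambda\tilde D_kr_{k+1}^n. \]
Put $A_{k+1}=A'\cap B(z',Rr_{k+1}/2)$ and $f_{k+1}=(g_k-y)/\lambda$. Then
\begin{gather}
g_k(A_{k+1})\subset U_{1-\sigma/2},\label{inner}\\
P_{k+1}\ge P_k+\tfrac{c_1}2(\alpha_k+\beta^k)-C_\lambda(D_k+\iota_k).\label{gain}
\end{gather}
Also $D_{k+1}\le\lambda^{-2n-2}\tilde D_k$. Thus $D_{k+1}\le C_\lambda\iota_k$ if the chart was renewed, and $D_{k+1}\le C_\lambda D_k$ if it was kept.

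We now verify \eqref{H} for $k+1$. Choose $\eps_1$ with $2C_\lambda\eps_1\le a$, and sum \eqref{gain} over the steps $0,\dotsc,k$. Since $P_0\ge4a$ and $P_{k+1}\le C$, we get $P_{k+1}\ge3a$ and
\begin{equation}\label{sum}
\sum_{j\le k}(\alpha_j+\beta^j)\le C,
\end{equation}
with $C$ independent of $\lambda$. By \eqref{tk}, $\sum_{j\le k}t_j\le C\eps_1+C\lambda\le\eta_0$. By \eqref{sum}, the chart has been kept at most $J_0=C/\beta_0$ times. Consequently
\[ \sum_{j\le k+1}D_j\le(J_0+2)C_\lambda^{J_0+1}\sum_{j\le k}\iota_j\le\eps_1 \]
if $\eps$ is small enough. This completes the induction.

\section{Size of the set of non-flat scales}

From now on constants may depend on all the parameters fixed above. By compactness there is $x\in K$ lying in the closure of every $A_k$ that was constructed. For $2Rr_k\le r\le4Rr_k$ we have $W_k\subset B(x,r)$ and
\[ \mu(B(x,r))\ge\mu(A_k)\ge cr_k^n\ge\delta r^n, \]
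where the last inequality fixes $\delta$. So \eqref{mono} gives
\[ \iota_k\le2^{-k-2}\eps+C\int_{2Rr_k}^{4Rr_k}\iota_\delta(x,r)\,\frac{dr}r. \]
These intervals are disjoint. Take $\eps_0=\eps/2C$. By (iii), either $k_1=\infty$ or
\begin{equation}\label{stop}
r_*(x)>2Rr_{k_1}.
\end{equation}
For $r_*(x)<r\le r_0$, the least $k$ with $Rr_k\le r$ therefore satisfies $k\le k_1$. Hence $\mu(B(x,r))\ge\mu(A_k)\ge c_0r^n$.

\begin{lemma}\label{leflat}
For each $\tau\in\,]0,1[$ there are $i\ge1$ and $\tau_1\in\,]0,\beta_0]$ such that the following holds. If $k+i\le k_1$ and $\beta^k+t_k+\iota_k\le\tau_1$, then $\mu$ is $\tau$-flat at $(x,r)$ for $\sigma r_{k+1}/4\le r\le\sigma r_k/4$.
\end{lemma}

\begin{proof}
The chart was renewed at step $k$. Rescale $d$ and $\mu$ so that $r_k=1$, and write $W=W_k$, $g=g_k$ and $N=N_{k+1}$. We choose a small $u>0$ depending on $\tau$, and then $\tau_1$ depending on $u$. Put $e(z,w)=|d(z,w)-N(g(z)-g(w))|$. By \eqref{gk}, $\iint_{W^2}e^2\,d\mu^2\le C\tau_1$.

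Let $Z_0$ consist of the points $z\in W$ with
\[ \mu\{w\in W:|g(w)-g(z)|\le u\}>2u^{2n+1},\qquad\mu\{w\in W:e(z,w)>u\}\le u^{2n+1}. \]
The set $g(W)$ is covered by $Cu^{-n}$ cubes of diameter $u$. So the first condition fails on a set of measure at most $Cu^{n+1}$. By Chebyshev's inequality the same is true of the second. Thus $\mu(W\setminus Z_0)\le Cu^{n+1}$.

For $z,z'\in Z_0$ there is $w$ with $|g(w)-g(z)|\le u$, $e(z,w)\le u$ and $e(z',w)\le u$. Then $d(z,w)\le Cu$, and so $e(z,z')\le Cu$.

Since $\theta(\tilde\nu_k)\ge a$ and $\beta(\tilde\nu_k)\le C\tau_1$, every ball $U(p,u)\subset U$ has $\tilde\nu_k$-measure at least $cu^n$. For small $u$ it therefore meets $g(Z_0)$.

Choose $i$ with $\lambda u<\lambda^i\le u$. Then $\mu(A_{k+i})\ge cu^n$, so there is $z_0\in Z_0\cap A_{k+i}$. We have $d(x,z_0)\le Ru$, and $g(z_0)\in U_{1-\sigma/2}$ by \eqref{inner}.

Let $r$ be as in the statement, so that $B(x,r)\subset W$. Put $Z=(Z_0\cup\{x\})\cap B(x,r)$, $h(x)=0$, and $h=g-g(z_0)$ elsewhere on $Z$. This map changes distances by at most $Cu$. If $N(v)\le r-C'u$ with $C'$ large, then $U(g(z_0)+v,u)\subset U$, because $|v|\le2N(v)$. This ball contains $g(z)$ for some $z\in Z_0$, and then $d(x,z)\le r$ and $N(h(z)-v)\le Cu$. As $r\ge\lambda\sigma/4$, all three flatness conditions hold if $u$ is small enough.
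\end{proof}

By \eqref{H} and \eqref{sum}, $\sum_{k<k_1}(\beta^k+t_k+\iota_k)\le C$. So Lemma~\ref{leflat} applies to all $k<k_1$ with at most $i+C/\tau_1$ exceptions. By \eqref{stop}, the intervals in the lemma for $k<k_1$, together with $[\sigma r_0/4,r_0]$, cover $]r_*(x),r_0]$. Each of them is covered by a bounded number of intervals $[t,2t]$. This proves Proposition~\ref{prop}.

\section{Converse results}

We use Kirchheim's theorem \cite[Lemma 4]{Kir} that an $n$-rectifiable space is covered, up to a null set, by countably many bi-Lipschitz images of subsets of $\R^n$.

\begin{proof}[Proof of Theorem~\ref{thm4}]
Embed $X$ in $\ell^\infty$. It suffices to consider a set $\gamma(F_0)$, where $F_0\subset\R$ is compact and $\gamma:F_0\to\ell^\infty$ is bi-Lipschitz. Extend $\gamma$ to a compactly supported Lipschitz map on $\R$.

We first prove the following estimate, which is essentially due to Schul \cite{Sch1}:
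\begin{equation}\label{schul}
\int_{\R^3}\frac{\partial(\gamma(a),\gamma(t),\gamma(t'))}{d(\{a,t,t'\})^3}\,da\,dt\,dt'<\infty.
\end{equation}
Put $l(u)=\int d(\gamma(a),\gamma(a+u))\,da$, so that $l(u)\le C\min\{u,1\}$. The part of the integral with $a<t<t'$ and $t'-a>\eps$ is at most
\[ \iint_{u,v>0,\ u+v>\eps}\frac{l(u)+l(v)-l(u+v)}{(u+v)^3}\,du\,dv=\eps^{-2}\int_0^\eps l(u)\,du\le C. \]
This gives \eqref{schul}.

Let $\pi:X\to F_0$ be a Borel map such that $\gamma(\pi y)$ is a nearest point to $y$ in $\gamma(F_0)$. Then $|a-\pi y|\le Cd(\gamma(a),y)$ for $a\in F_0$. By the maximal theorem we may restrict $a$ to a compact set $F\subset F_0$ on which $\pi_\#\mu([a-r,a+r])\le Cr$ for all $r$. Then $\mu(B(\gamma(a),r))\le Cr$ for $a\in F$. Write $\Delta(y)=d(y,\gamma(F))$.

Let $\nu_y$ be the unit mass at $\pi y$ if $\pi y\in F$. Otherwise let it be the uniform probability on the Whitney interval of $\R\setminus F$ containing $\pi y$. Then $\int\nu_y\,d\mu y\le C\Leb$. For $t$ in the support of $\nu_y$ and $a\in F$ we have
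\[ d(y,\gamma(t))\le C\Delta(y),\qquad|a-t|\le Cd(\gamma(a),y). \]
Hence, if also $t'$ lies in the support of $\nu_z$,
\[ \frac{\partial(\gamma(a),y,z)}{d(\{\gamma(a),y,z\})^3}\le C\,\frac{\partial(\gamma(a),\gamma(t),\gamma(t'))}{d(\{a,t,t'\})^3}+C\,\frac{\Delta(y)+\Delta(z)}{d(\{\gamma(a),y,z\})^3}. \]
Integrate over $t,t',y,z$ and $a\in F$. The first term gives a finite integral by \eqref{schul}. The second gives at most
\[ C\int_{\{\Delta>0\}}\int_F\frac{\Delta(y)}{(\Delta(y)+|a-\pi y|)^2}\,da\,d\mu y\le C\mu(X). \]
By \eqref{heron}, condition (a) holds at $\gamma(a)$ for almost every $a\in F$. The last claim now follows from Theorem~\ref{thm2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm5}]
(i) Let $S$ consist of the numbers $\sum_{k\ge1}a_k2^{-k}$ with $a_k\in\{0,1\}$ and $a_k=0$ whenever $k$ is a power of $2$. Put $A=e\sqrt n$ and $\omega(t)=t\log(A/t)$. This function is increasing and concave on $[0,\sqrt n]$, so $d(p,q)=\omega(|p-q|)$ is a metric on $Y=S^n$. The natural product measure gives each cylinder of level $k$ a mass comparable to $(k2^{-k})^n$, and hence to $\omega(2^{-k})^n$. Thus $Y$ is Ahlfors $n$-regular.

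If $r=\omega(t)$ and $p,q\in B(x,r)$, then $|p-q|\le2t$ and
\[ d(p,q)-|p-q|\log(A/t)=|p-q|\log(t/|p-q|)=O(t). \]
So $\iota(x,r)\le Ct/r\le C/\log(1/r)$.

When $k$ is a power of $2$ and $r=\omega(2^{-k})$, the cylinders of level $k-1$ have diameter at most $\sqrt n\,r$ and mutual distances at least $r$. Consider a bi-Lipschitz image of a set of positive measure in $\R^n$. Near a density point it contains, for all small $r$, a finite chain with steps less than $r$ and endpoints more than $\sqrt n\,r$ apart. So no such image lies in $Y$, and $Y$ has no $n$-rectifiable subset of positive measure.

(ii) First, $\mathcal K$ vanishes on all tuples from $n$-dimensional normed spaces. Otherwise, in some such space, $\mathcal K\ge c$ on the tuples $(p,p+v_2,\dotsc,p+v_m)$ with $(v_2,\dotsc,v_m)$ in a bounded open set $O$ whose dilates $2^{-k}O$ are disjoint. Let $0<\Leb(Z)<\infty$. By continuity of translations in $L^1$, each $2^{-k}O$ with $k$ large contributes at least $c'\Leb(Z)$ to the integral over $Z^m$. That integral is then infinite, contrary to the assumption.

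Consider $p_1,\dotsc,p_m\in Y$ with small Euclidean diameter $t$, and put $\eps=1/\log(A/t)$. Since $\omega(ut)/\omega(t)=u+O(\eps)$ for $u\le1$, we have $\mathcal K\le C\eps$ on this tuple. Call the tuple generic if all chords $p_i-p_j$, $i<j$, have length at least $\eps^{1/4}t$ and the lines they span make angles at least $\eps^{1/4}$ with each other. In that case the vectors
\[ v_{ij}=\frac{p_i-p_j}{\eps\,d(p_i,p_j)} \]
have lengths in $[1-C\eps\log(1/\eps),1]$. For small $\eps$, each $v_{ij}$ therefore maximizes $v\mapsto v\cdot v_{ij}$ on the convex hull of $U_{1/2}$ and all the vectors $\pm v_{kl}$. The norm with this unit ball satisfies $\|p_i-p_j\|=\eps\,d(p_i,p_j)$ for all $i,j$. So $\mathcal K=0$ on generic tuples.

In a non-generic tuple, some point lies within $C\eps^{1/4}t$ of one of boundedly many lines determined by the others. For $u\le1$, the $ut$-neighbourhood of a line meets $Y\cap U(p,2t)$ in a set of measure at most
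\[ Cu^{-1}\omega(ut)^n\le Cu^{n-1}(1+\log(1/u))^n\omega(t)^n\le Cu^{1/2}\omega(t)^n, \]
because $n\ge2$. The tuples with $2^{-k-1}<t\le2^{-k}$ have $\eps$ comparable to $1/k$. They thus contribute at most $Ck^{-1}k^{-1/8}$ to the integral over $Y^m$, and this is summable.

(iii) For a norm $N$ on $\R^n$ put
\[ I(N)=\Leb(\{N\le1\})^{-n-2}\det\int_{\{N\le1\}}v\otimes v\,dv. \]
This number is invariant under linear changes of coordinates. Polar coordinates show that on $\NN$ it is Lipschitz with respect to the $L^1(U)$-distance between the squared norms. They also show that $I(N_s)$ is real analytic in $s>-1$, where $N_s(v)=|v|+s|v_1|$ (a norm for $s\ge0$).

Only Euclidean norms minimize $I$. Indeed, in coordinates in which the volume is one and the matrix is scalar, $nI^{1/n}=\int_{\{N\le1\}}|v|^2\,dv$, and this is least only for the Euclidean ball. As $n\ge2$, the norm $N_s$ is not Euclidean for $s>0$, so $I(N_s)$ is not constant. Hence $|\frac d{ds}I(N_s)|\ge c$ on some interval $[s_0-2\eta,s_0+2\eta]\subset\,]0,1[$.

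Let $\mathbf r_j$ be the Rademacher function on $[0,1]$ that is constant on dyadic intervals of length $2^{-j}$. Define functions $s_k$ by $s_k=s_{k-1}+\frac\eta{2k}\mathbf r_{k^2}$ where $|s_{k-1}-s_0|\le\eta$, and $s_k=s_{k-1}$ elsewhere. This is a bounded martingale. By Kolmogorov's inequality it is never stopped on a set $F$ of measure at least $1/2$. Let $\varphi$ be a primitive of $\lim s_k$, and equip $[0,1]^n$ with the metric
\[ d(p,q)=|p-q|+|\varphi(p_1)-\varphi(q_1)|, \]
which is bi-Lipschitz equivalent to the Euclidean one. On a dyadic interval of length $2^{-k^2}$, the function $\varphi$ is within $C2^{-(k+1)^2}$ of an affine function of slope $s_k$.

Let $p_1\in F$, let $k$ be large, and put $r=2^{-k^2-1}$. On the two halves of the dyadic interval of length $4r$ containing $p_1$, the function $s_k$ takes values $s_+$ and $s_-$ that differ by $\eta/k$. Choose Euclidean balls $W_\pm\subset[0,1]^n$ of radius $r$ above these halves and contained in $B(p,C'r)$. On $W_\pm$ we have $d(y,z)=N_{s_\pm}(y-z)+O(4^{-k}r)$.

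For $C'r\le r'\le2C'r$ take a map into a space $V$ that realizes $\iota(p,r')$ up to $4^{-k}$. Restrict it to $W_\pm$, rescale it, and apply Lemma~\ref{letrunc}. If $\iota(p,r')$ is small, Lemma~\ref{lerig} applies with $a=1$, $m=\Leb|_U$ and $f$ the rescaled identity map of $W_\pm$. Since $\rho(f_\#m)=0$, it gives
\[ |I(N_{s_\pm})-I(V)|\le C(\iota(p,r')+4^{-k}). \]
But $|I(N_{s_+})-I(N_{s_-})|\ge c/k$. Thus $\iota(p,r')\ge c/k$ for all these $r'$ and all large $k$, and $\int_0^1\iota(p,r')\,dr'/r'=\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} J. Azzam and X. Tolsa, Characterization of $n$-rectifiability in terms of Jones' square function: Part II, \emph{Geom. Funct. Anal.} 25 (2015), 1371--1412.

\bibitem{Bate} D. Bate, Characterising rectifiable metric spaces using tangent spaces, \emph{Invent. Math.} 230 (2022), 995--1070.

\bibitem{BHS} D. Bate, M. Hyde and R. Schul, Uniformly rectifiable metric spaces: Lipschitz images, bi-lateral weak geometric lemma and corona decompositions, arXiv:2306.12933.

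\bibitem{CC} J. Cheeger and T. H. Colding, On the structure of spaces with Ricci curvature bounded below. I, \emph{J. Differential Geom.} 46 (1997), 406--480.

\bibitem{DS} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

\bibitem{ENV} N. Edelen, A. Naber and D. Valtorta, Effective Reifenberg theorems in Hilbert and Banach spaces, \emph{Math. Ann.} 374 (2019), 1139--1218.

\bibitem{FPZ} K. F\"assler, A. Pinamonti and K. Zambanini, On low-dimensional uniform rectifiability in Heisenberg groups, arXiv:2601.03837.

\bibitem{FV} K. F\"assler and I. Y. Violo, On various Carleson-type geometric lemmas and uniform rectifiability in metric spaces: Part 1, \emph{Rev. Mat. Iberoam.} 41 (2025), 2003--2054.

\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Goe} M. Goering, Characterizations of countably $n$-rectifiable Radon measures by higher-dimensional Menger curvatures, arXiv:1804.02497.

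\bibitem{GPW} A. Greven, P. Pfaffelhuber and A. Winter, Convergence in distribution of random metric measure spaces ($\Lambda$-coalescent measure trees), \emph{Probab. Theory Related Fields} 145 (2009), 285--322.

\bibitem{Hah} I. Hahlomaa, Menger curvature and rectifiability in metric spaces, \emph{Adv. Math.} 219 (2008), 1894--1915; arXiv:1212.0700.

\bibitem{Kir} B. Kirchheim, Rectifiable metric spaces: local structure and regularity of the Hausdorff measure, \emph{Proc. Amer. Math. Soc.} 121 (1994), 113--123.

\bibitem{Leg} J. C. L\'eger, Menger curvature and rectifiability, \emph{Ann. of Math.} 149 (1999), 831--869.

\bibitem{LW} G. Lerman and J. T. Whitehouse, High-dimensional Menger-type curvatures. Part II: $d$-separation and a menagerie of curvatures, \emph{Constr. Approx.} 30 (2009), 325--360.

\bibitem{Man} P. Mankiewicz, On extension of isometries in normed linear spaces, \emph{Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.} 20 (1972), 367--371.

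\bibitem{Men} K. Menger, Untersuchungen \"uber allgemeine Metrik, \emph{Math. Ann.} 100 (1928), 75--163.

\bibitem{Meu} M. Meurer, Integral Menger curvature and rectifiability of $n$-dimensional Borel sets in Euclidean $N$-space, \emph{Trans. Amer. Math. Soc.} 370 (2018), 1185--1250.

\bibitem{Sch1} R. Schul, Ahlfors-regular curves in metric spaces, \emph{Ann. Acad. Sci. Fenn. Math.} 32 (2007), 437--460.

\bibitem{Sch2} R. Schul, Bi-Lipschitz decomposition of Lipschitz functions into a metric space, \emph{Rev. Mat. Iberoam.} 25 (2009), 521--531.

\bibitem{Tol} X. Tolsa, Uniform rectifiability, Calder\'on--Zygmund operators with odd kernel, and quasiorthogonality, \emph{Proc. Lond. Math. Soc.} 98 (2009), 393--426.

\end{thebibliography}

\end{document}
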